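\documentclass[12pt]{amsart}
\usepackage{fullpage, amsmath, amsthm, amssymb, hyperref}

\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\Qbar{{\overline{\mathbb Q}}}
\def\Qtr{{\mathbb Q^{\operatorname{tr}}}}
\def\Ztr{{\mathbb Z^{\operatorname{tr}}}}
\def\OO{{\mathcal O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Defining totally real integers in totally imaginary fields with one quantifier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an algebraic integer $x\in\Qtr(i)$ is totally real if and only if $u^2=(9x+3)u+1$ for some algebraic integer $u\in \Qtr(i)$. This gives a short proof, in full generality, of Springer's theorem on the existential definability of totally real subrings. We also give an elementary proof of his undecidability theorems which removes their hypotheses on Julia Robinson numbers. Both arguments rest on the fact that a nonzero algebraic integer has a conjugate of absolute value at least $1$.
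\end{abstract}

\maketitle

\section{Introduction}

\subsection{A motivating example}
Our aim is a simple proof of the following theorem of Springer \cite[Theorem 1.1]{Spr24} and of its generalizations. The formula in the statement is not the one used there. Throughout, fields lie in $\Qbar\subseteq\CC$, the ring of integers of a field $L$ is $\OO_L$, and $\NN=\{0,1,2,\dots\}$. The algebraic numbers having only real conjugates form the field $\Qtr$, with ring of integers $\Ztr$. Definitions are in the language of rings and, unless stated otherwise, have no parameters.

\begin{theorem}\label{thm:example}
In the ring of integers of $\Qtr(i)$, the subring $\Ztr$ is defined by the existential formula
\begin{equation}\label{eq:formula}
	\exists u\quad u^2=(9x+3)u+1.
\end{equation}
The first-order theory of the ring of integers of $\Qtr(i)$ is undecidable.
\end{theorem}

\subsection{Main results}
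Following \cite{Spr24}, we call a totally real field $K$ \emph{closed under square roots} if it contains every totally real number whose square lies in $K$. The same formula proves the general definability theorem \cite[Theorem 1.3]{Spr24}.

\begin{theorem}[Theorem \ref{thm:def}]\label{thm:intro_def}
Let $L$ be a totally imaginary quadratic extension of a totally real field $K$. If $K$ is closed under square roots, then \eqref{eq:formula} defines $\OO_K$ in $\OO_L$.
\end{theorem}

For a totally real field $K_0$, let $K_0^{(2)}$ be the compositum of its extensions of degree at most $2$, and let $K_1=K_0^{(2)}\cap\Qtr$. The undecidability results \cite[Theorems 1.4 and 4.4]{Spr24} concern totally imaginary quadratic extensions of totally real fields $K\supseteq K_1$. The first assumes that $K_0$ is generated by infinitely many numbers $2\cos(2\pi/n)$, and the second imposes conditions on the Julia Robinson numbers of $\OO_{K_0}$ and $\OO_K$. Whatever $K_0$ is, the field $K_1$ contains $\sqrt n$ for all $n\in\NN$. Both results are therefore special cases of the next one.

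\begin{theorem}[Theorem \ref{thm:undec}]\label{thm:intro_undec}
Let $L$ be a totally imaginary quadratic extension of a totally real field $K$. If $\sqrt n\in K$ for all $n\in\NN$, then $\NN$ is first-order definable in $\OO_L$, and $\OO_L$ is undecidable.
\end{theorem}

\subsection{Proof method: Integers with small conjugates}
We keep two ideas from Springer's proof: a congruence can force a unit of $L$ to be real \cite[Corollary 2.7]{Spr24}, and real quadratic extensions provide units in terms of which integers can be written \cite[Lemma 3.1]{Spr24}. He uses the expression $u+u^{-1}$, which for real $u$ omits the interval $(-2,2)$. We use $u-u^{-1}$ instead. The equation $u-u^{-1}=c$ has totally real solutions for \emph{every} totally real $c$, and if $3\mid c$ it also supplies the congruence $u^2\equiv 1\bmod 3$. This leaves only an ambiguity of sign, which the choice $c=9x+3$ removes.

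For undecidability we follow J.~Robinson \cite{Rob59, Rob62} in bounding conjugates by sums of squares, and in defining $\NN$ by induction along a definable family of sets. Julia Robinson numbers enter her method because one must know when a bound on the conjugates leaves only finitely many elements. We avoid that question by adding one divisibility condition, which cuts the bounded set down to exactly $\{0,1,\dots,n\}$. The underlying principle, that a congruence and a bound together force an equality, is familiar from the work of Denef and Lipshitz on Hilbert's Tenth Problem \cite{DL78, Den80}.

\subsection{A comparison with earlier proofs}
The only earlier proof of Theorem \ref{thm:intro_def}'s definability assertion that we know is the original one. It studies the units of the orders $\ZZ+m\OO_L$, using Kronecker's theorem on roots of unity and the determination of the rings of integers of cyclotomic fields. Two successive difference-of-squares identities then express $128x$ through the squares of eight units. The proof below uses one unit and needs none of these ingredients.

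The undecidability proofs in \cite{Spr24} further require Siegel's theorem on sums of squares in number fields, Henson's undecidability criterion, and Julia Robinson numbers. More recently, Springer \cite{Spr26} strengthened \cite[Theorem 1.4]{Spr24} by building a definition of the roots of unity on top of the same non-maximal orders. Mazur, Rubin and Shlapentokh \cite{MRS26} then proved undecidability for the integers of every abelian extension of $\QQ$, using the theorem of Bajpai, Das, Kedlaya and Mello that the houses of cyclotomic integers are well ordered. Our proof of Theorem \ref{thm:intro_undec} quotes only Lagrange's theorem, that every natural number is a sum of four squares, and the undecidability of the first-order theory of $(\NN,+,\cdot)$. Combined with a proposition from \cite{MRS24}, the same argument also recovers these recent undecidability results; see Corollary \ref{cor:all}.

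\section{Conjugates and units}

We begin with the standard fact on which everything depends.

\begin{lemma}\label{lem:small}
If every conjugate of an algebraic integer $w$ has absolute value less than $1$, then $w=0$.
\end{lemma}
\begin{proof}
The product of the conjugates of $w$ is a rational integer of absolute value less than $1$, so it is zero.
\end{proof}

Let $L$ be a totally imaginary quadratic extension of a totally real field $K$, and let $x\mapsto\overline x$ be the nontrivial automorphism of $L/K$. Write $L=K(\delta)$ with $\delta^2\in K$. For any embedding $\sigma:L\to\CC$, the number $\sigma(\delta)$ is non-real and has a real square, so it is purely imaginary. Hence $\sigma(\overline x)$ is the complex conjugate of $\sigma(x)$, and in particular $|\sigma(\overline x)|=|\sigma(x)|$ for all $x\in L$.

The next lemma is a special case of \cite[Corollary 2.7]{Spr24} which admits a direct proof.

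\begin{lemma}\label{lem:unit}
If $\varepsilon\in\OO_L^\times$ and $\varepsilon\equiv1\bmod 3\OO_L$, then $\overline\varepsilon=\varepsilon$.
\end{lemma}
\begin{proof}
We also have $\overline\varepsilon\equiv 1\bmod 3\OO_L$, so $(\varepsilon-\overline\varepsilon)/(3\varepsilon)$ is an algebraic integer. Its conjugates have absolute value at most $2/3$, so it is zero by Lemma \ref{lem:small}.
\end{proof}

\section{Defining the totally real integers}

We prove the definability theorem in the more general form of \cite[Theorem 3.3]{Spr24}.

\begin{theorem}\label{thm:between}
Let $K_0$ and $K$ be totally real fields with $K\supseteq K_0^{(2)}\cap\Qtr$, and let $L$ be a totally imaginary quadratic extension of $K$. The set $X$ defined in $\OO_L$ by \eqref{eq:formula} satisfies
\[
	\OO_{K_0}\subseteq X\subseteq\OO_K.
\]
\end{theorem}
\begin{proof}
Let $x\in\OO_L$ and put $c=9x+3$.

Suppose that $x\in\OO_{K_0}$, and let $u$ be a root of $T^2-cT-1$. Then $u$ is an algebraic integer of degree at most $2$ over $K_0$. It is totally real because every conjugate of the discriminant $c^2+4$ is positive. Thus $u\in\OO_K$, and $x\in X$.

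Now suppose that $x\in X$, with witness $u\in\OO_L$. Since $u(u-c)=1$, the element $u$ is a unit and $c=u-u^{-1}$. Since $u^2=cu+1\equiv1\bmod 3\OO_L$, Lemma \ref{lem:unit} gives $\overline u^2=u^2$. Hence $\overline u=\pm u$, and so $\overline c=\pm c$. If $\overline c=-c$, then $x+\overline x=-2/3$, which is not an algebraic integer. Therefore $\overline c=c$, and $x\in\OO_K$.
\end{proof}

\begin{remark}
The coefficient $9x+3$ cannot be replaced by $3x$. In $\Qtr(i)$, the equation $u^2=3xu+1$ has the solution $x=i$, $u=i(3+\sqrt5)/2$.
\end{remark}

\begin{theorem}\label{thm:def}
Let $L$ be a totally imaginary quadratic extension of a totally real field $K$. If $K$ is closed under square roots, then \eqref{eq:formula} defines $\OO_K$ in $\OO_L$.
\end{theorem}
\begin{proof}
The preceding proof used the hypothesis $K\supseteq K_0^{(2)}\cap\Qtr$ only to know that the totally real number $u=(c\pm\sqrt{c^2+4})/2$ lies in $K$. It therefore applies here with $K_0=K$.
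\end{proof}

\section{Undecidability}

\subsection{Undecidability from a totally real subset}
In this subsection, $R$ is any ring of algebraic integers and $X\subseteq R$ is a definable set with $\NN\subseteq X\subseteq\Ztr$. For $t,a,b\in R$, let $F(t,a,b)$ be the set of $x\in X$ such that
\[
	a-x \text{ divides } b \text{ in } R
	\qquad\text{and}\qquad
	\exists y_1,\dots,y_4\in X\quad x^2+y_1^2+\dots+y_4^2=t.
\]
The relation $x\in F(t,a,b)$ is expressed by a single formula in $x,t,a,b$.

\begin{lemma}\label{lem:segments}
For each $n\in\NN$, there are $t,a,b\in\NN$ with $F(t,a,b)=\{0,1,\dots,n\}$.
\end{lemma}
\begin{proof}
Let $f(T)=T(T-1)\cdots(T-n)$. Choose an integer $a>n+(2n)^{n+1}$, and put $t=n^2$ and $b=f(a)$. If $k\in\{0,\dots,n\}$, then $a-k$ divides $b$, and $t-k^2$ is a sum of four squares of natural numbers by Lagrange's theorem. Thus $k\in F(t,a,b)$.

Conversely, let $x\in F(t,a,b)$. Since $x$ and the $y_j$ are totally real, every conjugate of $x$ lies in $[-n,n]$. The nonzero element $a-x$ divides both $f(a)$ and $f(a)-f(x)$, so $f(x)/(a-x)$ lies in $R$. The conjugates of this quotient have absolute value at most
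\[
	\frac{(2n)^{n+1}}{a-n}<1.
\]
By Lemma \ref{lem:small}, $f(x)=0$, that is, $x\in\{0,\dots,n\}$.
\end{proof}

\begin{theorem}\label{thm:criterion}
If a ring $R$ of algebraic integers has a definable subset $X$ with $\NN\subseteq X\subseteq\Ztr$, then $\NN$ is definable in $R$, and the first-order theory of $R$ is undecidable.
\end{theorem}
\begin{proof}
We claim that an element $z\in R$ lies in $\NN$ if and only if
\[
	\exists t,a,b\ \Bigl[\,0\in F(t,a,b)\ \wedge\ \forall x\in F(t,a,b)\ \bigl(x=z\ \vee\ x+1\in F(t,a,b)\bigr)\Bigr].
\]
If $z\in\NN$, the formula holds by Lemma \ref{lem:segments} with $n=z$. If it held for some $z\notin\NN$, then induction would give $\NN\subseteq F(t,a,b)$. Then $t$ would be a real number with $t\geq k^2$ for every $k\in\NN$, which is impossible. This proves the claim.

By restricting quantifiers to this definition of $\NN$, a decision procedure for $R$ would yield one for $(\NN,+,\cdot)$. Hence $R$ is undecidable.
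\end{proof}

Taking $X=R$ shows that every subring of $\Ztr$ is undecidable. For $\Ztr$ itself this is J.~Robinson's theorem \cite{Rob62}. The general statement is recorded as a conjecture, suggested by a remark of hers, in Fukuzaki's survey \cite{Fuk}.

\subsection{Undecidability in the totally imaginary case}
It remains to combine the two constructions.

\begin{theorem}\label{thm:undec}
Let $L$ be a totally imaginary quadratic extension of a totally real field $K$. If $\sqrt n\in K$ for all $n\in\NN$, then $\NN$ is first-order definable in $\OO_L$, and $\OO_L$ is undecidable.
\end{theorem}
\begin{proof}
The field $K$ contains $\QQ^{(2)}\cap\Qtr=\QQ(\{\sqrt n:n\in\NN\})$. By Theorem \ref{thm:between} with $K_0=\QQ$, the formula \eqref{eq:formula} defines a set $X$ with $\ZZ\subseteq X\subseteq\OO_K$. Now apply Theorem \ref{thm:criterion}.
\end{proof}

Theorem \ref{thm:example} is the case $K=\Qtr$ of Theorems \ref{thm:def} and \ref{thm:undec}.

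\begin{remark}
As in \cite{Spr24}, it follows that $\OO_L$ is not definable in the field $L=\Qtr(i)$. Indeed, $\Qtr$ is decidable by Fried, Haran and V\"olklein \cite{FHV94}, hence so is $L$, and hence so is every definable subring of $L$. Parameters do not help. They can be replaced by a single $\theta\in L$, and since $L/\QQ$ is Galois and $\OO_L$ is stable under automorphisms, we could then quantify over the roots of the minimal polynomial of $\theta$.
\end{remark}

We close with a by-product which is not needed for any of the results above.

\begin{corollary}\label{cor:all}
The ring $\OO_L$ is undecidable for every totally imaginary quadratic extension $L$ of a totally real field $K$.
\end{corollary}
\begin{proof}
If $K=\QQ$, then $L$ is a number field, and rings of integers of number fields are undecidable \cite{Rob59}. If $K\neq\QQ$, then $\OO_L$ has a totally real subring which is first-order definable without parameters, by \cite[Proposition 2.11]{MRS24}; see also the restatement in \cite[\S3]{MRS26}. Apply Theorem \ref{thm:criterion} with this subring as $X$.
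\end{proof}

\end{document}
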